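\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{plain}
\newtheorem{Theorem}[equation]{Theorem}
\newtheorem{Lemma}[equation]{Lemma}
\newtheorem{Proposition}[equation]{Proposition}
\newtheorem{Fact}[equation]{Fact}
\theoremstyle{definition}
\newtheorem{Conjecture}[equation]{Conjecture}
\newtheorem{Assumption}[equation]{Assumption}
\theoremstyle{remark}
\newtheorem{Remark}[equation]{Remark}
\newtheorem{Example}[equation]{Example}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\PP}{\mathbb P}
\newcommand{\T}{\mathbb T}
\newcommand{\cO}{\mathcal O}
\newcommand{\cS}{\mathcal S}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\wt}{\operatorname{wt}}
\newcommand{\ddb}{\sqrt{-1}\,\partial\overline{\partial}}
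\newcommand{\cse}{c_{\mathrm{SE}}}
\newcommand{\ckr}{c_{\mathrm{KR}}}

\begin{document}
\title[Sasaki-Einstein metrics over blown-up bundles]
{Sasaki-Einstein metrics over blown-up $\PP^1$-bundles and the
Mabuchi--Nakagawa conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}
\thanks{2020 {\it Mathematics Subject Classification.}
Primary 53C25; Secondary 32Q20, 14J45}

\begin{abstract}
We extend the existence theorem of Mabuchi and Nakagawa for
Sasaki-Einstein metrics from $\PP^1$-bundles to their blow-ups along a
divisor in a section, in the form of a necessary and sufficient
condition. As an application, we find in every dimension at least six a
Fano manifold which has a K\"ahler-Ricci soliton, but whose canonical
cone has no Ricci-flat K\"ahler cone metric. This disproves the
Mabuchi--Nakagawa conjecture. The converse of the conjecture is also
shown to be false.
\end{abstract}
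\maketitle

\section{Introduction}

Sasaki-Einstein manifolds are the links of Ricci-flat K\"ahler cones,
and every Fano manifold $M$ provides a candidate for such a cone, namely
the complement $K_M^\times$ of the zero section in its canonical line
bundle. We say that the $S^1$-bundle associated to $K_M$ {\it admits a
Sasaki-Einstein metric} if the complex manifold $K_M^\times$ carries a
Ricci-flat K\"ahler cone metric with compact link. The {\it Reeb field}
$J(r\partial_r)$, where $r$ is the radial function, need not be tangent
to the fibers. For this reason $M$ need not be K\"ahler-Einstein, and
the following was proposed in \cite{MN}:

\begin{Conjecture}[Mabuchi--Nakagawa]\label{conj}
If a Fano manifold $M$ has a K\"ahler-Ricci soliton, then the
$S^1$-bundle associated to $K_M$ admits a Sasaki-Einstein metric for
some Reeb field.
\end{Conjecture}

The toric case follows from \cite{FOW}. The main theorem of \cite{MN}
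settles the case of the Koiso--Sakane $\PP^1$-bundles, and Apostolov,
Jubert and Lahdili \cite{AJL} treated semisimple principal fibrations
with toric fibers. Results of Wang \cite{Wang} and Delcroix \cite{Del}
cover many threefolds. Apostolov, Lahdili and Legendre \cite{ALL} proved
that the conclusion holds for $M\times\PP^k$ with $k$ large. H\"attig,
Hausen and S\"u\ss{} \cite{HHS} found singular del Pezzo surfaces for
which the analogous statement fails. To our knowledge, the conjecture
itself has remained open.

\medskip
We enlarge the class of \cite{MN} by allowing the $\PP^1$-fibers to
degenerate. Let $W=V\times Z$ be a product of Fano manifolds of
dimensions $p$ and $n$, where one of the factors may be a point. Let
$L=L_V\boxtimes L_Z$ be a line bundle on $W$, and let $D\subset V$ be a
smooth divisor, possibly empty.

\begin{Assumption}\label{ass}
(1) $Z$ has a K\"ahler form $\omega_0$ with $\Ric(\omega_0)=\omega_0$,
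and $L_Z$ has a Hermitian metric $h$ whose curvature form
$\theta=-\ddb\log h$ has constant eigenvalues
$\mu_1,\dots,\mu_n\in(-1,1)$ relative to $\omega_0$.

\smallskip\noindent
(2) $c_1(L_V)=\lambda c_1(V)$ and $c_1(D)=\delta c_1(V)$, where
$\lambda<1$ and $0\le\delta<1+\lambda$. If $V$ is a point, we put
$\lambda=\delta=0$.
\end{Assumption}

\noindent
Let $M=M_W^{L,D}$ be the blow-up of the compactification
$\PP(L\oplus\cO_W)$ of $L$ along the copy of $\Delta:=D\times Z$ in the
zero section. This is a Fano manifold of dimension $N=p+n+1$. Let
$S_W^{L,D}$ be the $S^1$-bundle associated to $K_M$. With
$x_\pm:=\max\{\pm x,0\}$, put
$$
\phi(x):=1+\lambda x-\delta x_+,\qquad
f(x):=\phi(x)^p\prod_{k=1}^n(1+\mu_kx),\qquad -1\le x\le1.
$$
We call a continuous function $w$ on a compact interval {\it balanced}
if $\int w\,dx>0$ and $\int xw\,dx=0$, and we then write
$$
c(w):=\int x_+w\,dx\Big/\int w\,dx .
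$$
There are unique numbers $b\in(-1,1)$ and $\tau\in\R$ for which
$(1+bx)^{-N-2}f$ and $e^{-\tau x}f$ are balanced. They define a Reeb
field $\xi_b$ (see Section~\ref{sec:se}) and two constants
$$
\cse:=c\bigl((1+bx)^{-N-2}f\bigr),\qquad \ckr:=c\bigl(e^{-\tau x}f\bigr).
$$
We also write $x$ for the normalized moment map of the rotation of the
fibers of $M\to W$. K-polystability of a pair with a real coefficient is
recalled in Section~\ref{sec:sol}. Our results are as follows:

\begin{Theorem}\label{thm:main}
Under Assumption~\ref{ass}, we have $0<\ckr\le\cse\le\frac14$, and the
following hold.

\smallskip\noindent
{\rm(1)} $S_W^{L,D}$ admits a Sasaki-Einstein metric with Reeb field
$\xi_b$ if and only if $(V,\cse D)$ is K-polystable. In that case every
K\"ahler class on $K_M$ contains a complete Ricci-flat K\"ahler metric.

\smallskip\noindent
{\rm(2)} If $V$ is K\"ahler-Einstein and $(V,\frac14D)$ is K-polystable,
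then the condition in {\rm(1)} is satisfied for all $Z$ and $L$.

\smallskip\noindent
{\rm(3)} $M$ has a K\"ahler-Ricci soliton with Ricci potential $-\tau x$
if and only if $(V,\ckr D)$ is K-polystable.

\smallskip\noindent
{\rm(4)} If $\Aut^0(W,\Delta)$ is semisimple or trivial, then {\rm(1)}
and {\rm(3)} remain true with no restriction on the Reeb field or on the
Ricci potential.
\end{Theorem}

\begin{Theorem}\label{thm:counter}
Conjecture~\ref{conj} is false in every dimension $N\ge6$. For instance,
let $Q^5$ be the smooth quadric fivefold, and let $M$ be the blow-up of
$\PP(\cO_{Q^5}(4)\oplus\cO_{Q^5})$ along a smooth hyperplane section of
the section with normal bundle $\cO_{Q^5}(4)$. Then $M$ has a
K\"ahler-Ricci soliton, but $K_M^\times$ has no Ricci-flat K\"ahler cone
metric. The converse of Conjecture~\ref{conj} is false in every
dimension $N\ge122$.
\end{Theorem}

When $V$ is a point, Theorem~\ref{thm:main}\,(2) is the main theorem of
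\cite{MN}, whose parameter $a$ equals $-b/(1+b)$. We do not decide the
conjecture in dimensions $3$, $4$ and $5$.

\begin{Remark}
The reduction from $M$ to a pair $(V,cD)$ is not our idea. For
K\"ahler-Einstein metrics on such blow-ups it is due to Mallory
\cite{Mal}, following \cite{CDFKM}. For weighted solitons it was
developed by Miao and Wang \cite{MW} and, in a general form, by Wang
\cite{Wang}; we include a direct proof of the version that we need.
Delcroix \cite{Del} showed, using quadrics and their blow-ups, that the
existence of a weighted soliton can depend on the weight. Interpolation
in $c$ goes back to Li and Sun \cite{LS}. Our contribution is the
determination and comparison of the two constants, the universal bound
$\frac14$, and the examples in which a wall of K-stability separates
$\ckr$ from $\cse$.
\end{Remark}

\section{Weighted solitons on $M_W^{L,D}$}\label{sec:sol}

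Let a compact torus $T$ act on a Fano manifold $Y$. The canonical lift
of the action gives a weight decomposition
$H^0(Y,-mK_Y)=\bigoplus_\chi R_{m,\chi}$. We normalize the moment map
$\mathbf m$ of an invariant K\"ahler form $\omega\in2\pi c_1(Y)$ so that
its Duistermaat--Heckman measure $\mathrm{DH}$, supported on the moment
polytope $P$, is the limit distribution of the points $\chi/m$. For a
smooth function $g>0$ on $P$, we call $\omega$ a {\it $g$-soliton} if
$$
\Ric(\omega)-\omega=\ddb\log g(\mathbf m).
$$
K\"ahler-Ricci solitons correspond to $g=e^{\langle\xi,\cdot\rangle}$.
If a $g$-soliton exists, then the weighted Futaki invariant vanishes
(see \cite[Section 1.2]{Li}):
\begin{equation}\label{eq:fut}
\int_P y\,g(y)\,\mathrm{DH}(dy)=0 .
\end{equation}

By a divisorial valuation we mean a positive rational multiple of
$\ord_E$, where $E$ is a prime divisor over $Y$. For a $T$-invariant
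divisorial valuation $\nu$, let $A_Y(\nu)$ be its log discrepancy.
Choose bases $\{s_{\chi,i}\}$ of the spaces $R_{m,\chi}$ compatible with
the filtration by $\nu$, and put
$$
\cS_g(\nu):=\lim_{m\to\infty}
\frac{\sum_{\chi,i}g(\chi/m)\,\nu(s_{\chi,i})}{m\sum_{\chi,i}g(\chi/m)},
\qquad \beta^g(\nu):=A_Y(\nu)-\cS_g(\nu).
$$
For $g=1$ we write $\cS_Y(\nu)$. A valuation is {\it toric} for an
algebraic torus $\T$ if it is of the form
$\wt_\xi(\sum u_\chi)=\min\{\langle\chi,\xi\rangle\,;\,u_\chi\ne0\}$,
where the $u_\chi$ are $\T$-eigenfunctions of weight $\chi$. We use the
Yau--Tian--Donaldson theorem for $g$-solitons in its valuative form:

\begin{Fact}[\cite{HL}, \cite{BLXZ}; see {\cite[Theorems 1.17 and
1.21]{Li}}]\label{fact:ytd}
Let $\T$ be a maximal torus of $\Aut(Y)$ containing $T$. Then $Y$ has a
$g$-soliton if and only if $\beta^g(\nu)\ge0$ for all $\T$-invariant
divisorial valuations $\nu$, with equality only for toric $\nu$.
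\end{Fact}

Fix a maximal torus $\T_V$ of $\Aut(V,D)$. For a real number $c$ and a
divisorial valuation $\nu$ on $V$, put
$$
\beta_c(\nu):=A_V(\nu)-c\,\nu(D)-(1-c\delta)\,\cS_V(\nu).
$$
We call $(V,cD)$ {\it K-polystable} if $\beta_c(\nu)\ge0$ for all
$\T_V$-invariant $\nu$, with equality only for toric $\nu$. For log Fano
pairs with rational $c$, this is equivalent to the usual definition
(see \cite{LXZ}, \cite{Xu}). If $V$ is K\"ahler-Einstein, then
$\beta_0\ge0$ on all divisorial valuations. Since $\beta_c$ is affine in
$c$, we have:

\begin{Lemma}\label{lem:interp}
If $\beta_{c'}\ge0$ on all $\T_V$-invariant divisorial valuations and
$(V,c''D)$ is K-polystable, then $(V,cD)$ is K-polystable for every $c$
strictly between $c'$ and $c''$.
\end{Lemma}

We now turn to $M$. Scalar multiplication on $L$ induces an action of
$\C^*$ on $M$. Its fixed locus consists of the section $W_\infty$ at
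infinity, the strict transform of the zero section, and the copy of
$\Delta$ formed by the nodes of the reducible fibers. On these, $-K_M$
restricts to the ample classes
$$
-K_W-L,\qquad -K_W+L-\Delta,\qquad -K_W|_\Delta .
$$
The closures of the one-dimensional orbits have anticanonical degree $1$
or $2$ and lie in finitely many numerical classes. Every curve
degenerates to an invariant cycle, so $-K_M$ minus a small ample class
is nef. Thus $M$ is Fano.

An element of the identity component of the centralizer of $\C^*$ in
$\Aut(M)$ preserves each fixed component. It therefore acts by a bundle
automorphism on the open set $L^{-1}$ of points flowing to $W_\infty$,
and the induced automorphism of $W$ preserves $\Delta$. Conversely,
every element of $\Aut^0(W,\Delta)=\Aut^0(V,D)\times\Aut^0(Z)$ lifts to
$L$, because $\operatorname{Pic}(W)$ is discrete. Hence this identity
component is an extension of $\Aut^0(W,\Delta)$ by $\C^*$. If $\T_Z$ is
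a maximal torus of $\Aut(Z)$, then the inverse image $\T$ of
$\T_V\times\T_Z$ is a maximal torus of $\Aut(M)$.

Take local coordinates $w^1,\dots,w^{N-1}$ on $W$ and a fiber coordinate
$\zeta$ on $L$, and put
$\Theta:=\partial_{w^1}\wedge\dots\wedge\partial_{w^{N-1}}\wedge
\zeta\partial_\zeta$. A $\C^*$-eigensection of $-mK_M$ has the form
$\sigma\zeta^{-j}\Theta^m$, where $\sigma$ is a section of $-mK_W+jL$.
Regularity along the two sections means $|j|\le m$. Vanishing to order
$m$ along the center of the blow-up means $\ord_\Delta\sigma\ge j$.
Therefore
\begin{equation}\label{eq:sections}
H^0(M,-mK_M)=\bigoplus_{j=-m}^mR_{m,j},\quad
R_{m,j}\cong H^0(W,-mK_W+jL-j_+\Delta).
\end{equation}
The $V$-factor of this line bundle has Chern class $m\phi(j/m)c_1(V)$,
and $\phi>0$ on $[-1,1]$. By Kodaira vanishing and Riemann--Roch,
$$
\dim R_{m,j}=m^{N-1}\bigl(Cf(j/m)+o(1)\bigr)
$$
uniformly in $j$, with a constant $C>0$. For $T=S^1\subset\C^*$ we thus
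have $P=[-1,1]$, and $\mathrm{DH}$ is proportional to $f\,dx$.

\medskip
Let $g>0$ be a smooth function on $[-1,1]$ such that $gf$ is balanced,
and put $c:=c(gf)$. We compare $\beta^g$ with $\beta_c$. Let $\nu$ be a
$\T_V$-invariant valuation on $V$, divisorial or trivial, and extend it
to $W$ by $\ord_E\mapsto\ord_{E\times Z}$. Choose the $w^i$ and $\zeta$
algebraic and regular at the generic point of its center. For $s\in\Q$,
define a valuation on $\C(M)=\C(W)(\zeta)$ by
$$
\nu_s\Bigl(\sum_i u_i\zeta^i\Bigr):=\min_i\{\nu(u_i)+si\}.
$$
It is divisorial or trivial. It is $\T$-invariant, because an element of
$\T$ multiplies $\zeta$ by a unit at the generic point of the center of
$\nu$. Moreover, $\nu_s$ is toric if and only if $\nu$ is toric. Indeed,
a toric valuation on $M$ restricts to a toric valuation on $V$.
Conversely, if $\nu=\wt_\xi$, then every lift of $(\xi,0)$ to $\T$
defines a $\C^*$-invariant extension of $\nu$, and its value on $\zeta$
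can be prescribed by changing the lift.

Write $\nu_s(\Theta)$ for the order of $\Theta$ as a rational section of
$-K_M$. Then $A_M(\nu_s)-\nu_s(\Theta)$ is the log discrepancy of
$\nu_s$ relative to the form
$\Theta^{-1}=dw^1\wedge\dots\wedge dw^{N-1}\wedge d\zeta/\zeta$, and so
it can be computed on any birational model. Suppose that $\nu=\ord_E$,
and take a model of $W$ on which $E\times Z$ has local equation $t=0$.
There $\Theta^{-1}$ is $t^{A_V(\nu)}$ times a generator of the
logarithmic top forms along $t\zeta=0$, and $\nu_s$ is monomial in $t$
and $\zeta^{\pm1}$. Hence
$$
A_M(\nu_s)=A_V(\nu)+\nu_s(\Theta).
$$
By homogeneity this holds for every divisorial $\nu$, and it is clear
for trivial $\nu$. On the other hand,
$$
\nu_s(\sigma\zeta^{-j}\Theta^m)=\nu(\sigma)-sj+m\,\nu_s(\Theta).
$$
The $V$-factors in \eqref{eq:sections} are powers of one ample line
bundle, with exponents tending to infinity uniformly in $j$. So the
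average of $\nu(\sigma)$ over a compatible basis of $R_{m,j}$ is
$$
j_+\nu(D)+m\bigl(\phi(j/m)\,\cS_V(\nu)+o(1)\bigr),
$$
uniformly in $j$. With respect to $gf\,dx$, the means of $x$, $x_+$ and
$\phi$ are $0$, $c$ and $1-c\delta$. Summing over $j$, we obtain
\begin{equation}\label{eq:beta}
\beta^g(\nu_s)=A_V(\nu)-c\,\nu(D)-(1-c\delta)\,\cS_V(\nu)=\beta_c(\nu).
\end{equation}
By Fact~\ref{fact:ytd}, if $M$ has a $g$-soliton, then $(V,cD)$ is
K-polystable.

\medskip
Conversely, suppose that $(V,cD)$ is K-polystable. Let $X$ be the
manifold constructed from $(V,L_V,D)$, with $Z$ replaced by a point, and
give it the weight $g_X(x):=g(x)\prod_k(1+\mu_kx)$. Since
$g_X\phi^p=gf$, formula \eqref{eq:beta} holds on $X$ with the same $c$.
Every divisorial valuation on $X$ invariant under the maximal torus is
of the form $\nu_s$, by \cite[Lemmas 4.1 and 4.2]{BHJ}. Thus
Fact~\ref{fact:ytd} gives a $g_X$-soliton $\omega_X$ on $X$. In other
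words, the volume form $\Omega_X:=g_X(x)\,\omega_X^{p+1}$ satisfies
$\Ric(\Omega_X)=\omega_X$.

We transfer $\omega_X$ to $M$ by the Calabi ansatz, as in \cite{MN} and
\cite{AJL}. The map $M\to Z$ is the bundle with fiber $X$ associated to
$L_Z$, and $h$ reduces its structure group to $S^1$. So
$\Omega:=\Omega_X\wedge\omega_0^n$ is a well-defined smooth volume form
on $M$. In local coordinates $v$ on $V$, write
$$
\Omega_X=e^{-u(v,\rho)}\,|dv\wedge d\zeta/\zeta|^2,\qquad
\rho=-\log|\zeta|^2,
$$
so that $x=\partial u/\partial\rho$. Then $\Omega$ is obtained by
replacing $\rho$ with $-\log(|\zeta|^2h)$ and multiplying by
$\omega_0^n$. At a given point of $Z$, choose a frame of $L_Z$ in which
$h=1$ and $dh=0$. Along the fiber over this point,
$$
\omega:=\Ric(\Omega)=\omega_X+(\omega_0+x\theta),
$$
first on the open set where $\zeta\ne0,\infty$ and then everywhere by
continuity. This form is positive, its moment map is $x$, and
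$$
g(x)\,\omega^N=\binom Nn g(x)\prod_{k=1}^n(1+\mu_kx)\,
\omega_X^{p+1}\wedge\omega_0^n=\binom Nn\Omega .
$$
So $\omega$ is a $g$-soliton, and we have proved:

\begin{Proposition}\label{prop:red}
Let $g>0$ be a smooth function on $[-1,1]$ such that $gf$ is balanced.
Then $M$ has a $g$-soliton if and only if $(V,c(gf)D)$ is K-polystable.
\end{Proposition}

\section{Sasaki-Einstein metrics on $S_W^{L,D}$}\label{sec:se}

In this section we prove Theorem~\ref{thm:main}. Sections of $-mK_Y$ are
functions on $K_Y^\times$, and $T\times S^1$ acts on $K_Y^\times$, the
second factor by rotating the fibers. We need two known results.

\begin{Fact}[{\cite[Proposition 2]{AJL}}; see also \cite{Li}]
\label{fact:se}
Let $N=\dim Y$. The Reeb field of a $T\times S^1$-invariant Ricci-flat
K\"ahler cone metric on $K_Y^\times$, if it is tangent to $T\times S^1$,
has weight $(N+1)(m+\langle\xi,\chi\rangle)$ on $R_{m,\chi}$ for some
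$\xi\in\operatorname{Lie}T$ with $1+\langle\xi,\cdot\rangle>0$ on $P$.
For such a $\xi$, a metric of this kind exists if and only if $Y$ has a
$(1+\langle\xi,\cdot\rangle)^{-N-2}$-soliton.
\end{Fact}

\begin{Fact}[Matsushima's theorem for cones; see {\cite[Appendix]{DS}}]
\label{fact:mat}
For a Ricci-flat K\"ahler cone, the identity component of the group of
automorphisms commuting with the Reeb field is the complexification of
its subgroup of isometries. In particular, each of its compact subgroups
is conjugate to a group of isometries.
\end{Fact}

The function $t\mapsto\int_{-1}^1x(1+tx)^{-N-2}f\,dx$ is strictly
decreasing on $(-1,1)$. Since $f(\pm1)>0$, it tends to $\mp\infty$ as
$t\to\pm1$. This gives the existence and uniqueness of $b$, and the same
argument applies to $\tau$. Let $\xi_b$ be the vector field on
$K_M^\times$ with weight $(N+1)(m+bj)$ on $R_{m,j}$.

The equivalence in Theorem~\ref{thm:main}\,(1) now follows from
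Facts~\ref{fact:se} and \ref{fact:mat} and Proposition~\ref{prop:red}
with $g=(1+bx)^{-N-2}$. By Goto \cite{Goto}, every K\"ahler class on a
resolution of a Ricci-flat K\"ahler cone with trivial canonical bundle
contains a complete Ricci-flat K\"ahler metric. This applies to $K_M$
and completes (1). Statement (3) is Proposition~\ref{prop:red} with
$g=e^{-\tau x}$.

\medskip
Next we compare the constants, using the classical cut criterion for the
convex order. Let $w_1$ and $w_2$ be balanced functions on the same
interval, normalized to have integral $1$. We allow $w_1$ to change
sign. Suppose that $\{w_2<w_1\}$ is an interval with endpoints
$x_1<x_2$, and let $\ell$ be the affine function equal to $x_+$ at $x_1$
and $x_2$. By the convexity of $x_+$, we have
$(x_+-\ell)(w_2-w_1)\ge0$. Since $\int\ell\,(w_2-w_1)\,dx=0$, it follows
that $c(w_1)\le c(w_2)$. If $\{w_2<w_1\}$ is empty, then $w_1=w_2$.
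Hence:

\begin{Lemma}\label{lem:cut}
Let $w_1$ and $w_2$ be balanced on the same interval, and suppose that
$\{w_2<\kappa w_1\}$ is an interval or empty for each $\kappa>0$. Then
$c(w_1)\le c(w_2)$. This applies in particular if $w_1,w_2>0$ and
$\log(w_2/w_1)$ is convex.
\end{Lemma}

As $\tau x-(N+2)\log(1+bx)$ is convex, we get $0<\ckr\le\cse$.

To estimate $\cse$, fix $t\in(-1,1)$ and substitute $y=x/(1+tx)$. The
variable $y$ runs over $[-\frac1{1-t},\frac1{1+t}]$. Put
\begin{align*}
f_t(y)&:=\bigl(1+(\lambda-t)y-\delta y_+\bigr)^p
\prod_{k=1}^n\bigl(1+(\mu_k-t)y\bigr),\\
w_t(y)&:=\bigl(1+(b-t)y\bigr)^{-N-2}f_t(y).
\end{align*}
We have $f(x)=(1+tx)^{N-1}f_t(y)$, $dx=(1+tx)^2dy$ and
$1+tx=(1-ty)^{-1}$. Therefore
$$
(1+bx)^{-N-2}f(x)\,dx=(1-ty)\,w_t(y)\,dy,\qquad x_\pm(1-ty)=y_\pm .
$$
It follows that $w_t$ is balanced and that
\begin{equation}\label{eq:subst}
\cse=c(w_t)\qquad\text{for every } t\in(-1,1).
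\end{equation}

We first take $t=b$. Then $w_b=f_b$ is positive and log-concave on
$[-r_-,r_+]$, where $r_\pm:=1/(1\pm b)$. Let $e_+$ and $e_-$ be the
means of $|y|$ with respect to $f_b\,dy$ on $[0,r_+]$ and on $[-r_-,0]$.
Since $f_b$ is balanced, $1/\cse=1/e_++1/e_-$. Let $\gamma$ be a
supergradient of $\log f_b$ at $0$. On each side of $0$, the function
$e^{-\gamma y}f_b$ is nonincreasing in $|y|$. So Chebyshev's integral
inequality gives
$$
e_\pm\le r_\pm\,q(\pm\gamma r_\pm),\qquad
q(a):=\int_0^1se^{as}ds\Big/\int_0^1e^{as}ds .
$$
Integrating by parts twice, we find
$$
3\int_0^1e^{as}ds-(6-a)\int_0^1se^{as}ds
=a^2\int_0^1s^2(1-s)e^{as}ds\ge0,
$$
that is, $1/q(a)\ge2-a/3$ for all real $a$. Consequently
$$
\frac1{\cse}\ge\Bigl(\frac2{r_+}-\frac\gamma3\Bigr)
+\Bigl(\frac2{r_-}+\frac\gamma3\Bigr)=4 .
$$
If $D\ne\emptyset$, then $\log f_b$ has a corner at $0$, so one of the
two Chebyshev inequalities is strict. We conclude:

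\begin{Lemma}\label{lem:quarter}
We have $\cse\le\frac14$, with strict inequality if $D\ne\emptyset$.
\end{Lemma}

Together with Lemma~\ref{lem:interp}, this proves
Theorem~\ref{thm:main}\,(2).

For the examples we also need a lower bound which does not involve $b$.
For any $t\in(-1,1)$, put
$$
I_k^+:=\int y_+^kf_t\,dy,\quad I_k^-:=\int y_-^kf_t\,dy\quad(k=1,2),
\qquad I_k:=\int y^kf_t\,dy\quad(k=0,1,2).
$$
The function $(I_2-I_1y)f_t$ has first moment $0$, and its integral
$I_0I_2-I_1^2$ is positive by the Cauchy--Schwarz inequality. So it is
balanced. Since $w_t/f_t$ is convex, the set on which it is smaller than
a given affine function is an interval or empty. Lemma~\ref{lem:cut} and
\eqref{eq:subst} yield
\begin{equation}\label{eq:lower}
\cse\ge\frac{I_2I_1^+-I_1I_2^+}{I_0I_2-I_1^2}.
\end{equation}

\medskip
It remains to prove (4), for which we must control arbitrary Reeb
fields. Let $Y$ be a Fano manifold of dimension $N\ge2$, let $T$ be a
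maximal compact torus of $\Aut(Y)$, and suppose that $K_Y^\times$
carries a Ricci-flat K\"ahler cone metric. Let $T'$ be the closure of
the Reeb flow. The ring $R'$ of $T'$-finite holomorphic functions has
finite-dimensional weight spaces, and $\operatorname{Spec}R'$ is the
cone with its vertex added (see \cite[Theorem 3.1]{vC}).

Expand a holomorphic vector field on $K_Y^\times$ in a Laurent series
along the fibers. Its term of degree $-k<0$ is a section of an extension
of $T_Y\otimes K_Y^k\cong\Omega_Y^{N-1}\otimes K_Y^{k-1}$ by $K_Y^k$.
Neither bundle has a nonzero section, by Akizuki--Nakano vanishing and
$h^{N-1,0}(Y)=0$. So the vector field extends to $K_Y$ and is tangent to
the zero section. In particular, $T'$ acts on $K_Y$ and preserves the
zero section. Holomorphic functions on $K_Y^\times$ also extend to
$K_Y$, and $T'$ preserves their filtration $F^m$ by the order of
vanishing along the zero section. Here $F^m/F^{m+1}=H^0(Y,-mK_Y)$.

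Let $\mathcal E$ be the average over $T'$ of the Euler vector field of
the fibers. It commutes with $T'$, preserves the filtration, and acts on
$F^m/F^{m+1}$ as multiplication by $m$. Hence it is diagonalizable on
each weight space of $R'$, and its eigenspaces define a grading
$R'=\bigoplus_{m\ge0}R'_m$. A nonzero element of $R'_m$ vanishes to
order exactly $m$, so the leading term gives an injection
$R'_m\to F^m/F^{m+1}$. This map is also surjective: $R'$ is dense in
$F^0$, so it maps onto the finite-dimensional space $F^0/F^{m+1}$, in
which $F^m/F^{m+1}$ is the $m$-eigenspace of $\mathcal E$. Thus
$R'\cong\bigoplus_mH^0(Y,-mK_Y)$ as graded rings, and $T'$ preserves the
grading.

Passing to spectra, we obtain a biholomorphism of $K_Y^\times$ which
conjugates $T'$ into $\Aut(Y)\times\C^*$. After a further conjugation,
$T'\subset T\times S^1$. Fact~\ref{fact:mat} now gives:

\begin{Lemma}\label{lem:reeb}
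If $K_Y^\times$ has a Ricci-flat K\"ahler cone metric, then it has a
$T\times S^1$-invariant one whose Reeb field is tangent to
$T\times S^1$.
\end{Lemma}

Assume that $\Aut^0(W,\Delta)$ is semisimple or trivial, and let $T$ be
the maximal compact subgroup of $\T$. If $S_W^{L,D}$ admits any
Sasaki-Einstein metric, then by Lemma~\ref{lem:reeb} and
Fact~\ref{fact:se}, $M$ has a
$(1+\langle\xi,\cdot\rangle)^{-N-2}$-soliton for some
$\xi\in\operatorname{Lie}T$. By \eqref{eq:fut}, $\xi$ is the unique
critical point of the strictly convex function
$$
\xi\longmapsto\int_P(1+\langle\xi,y\rangle)^{-N-1}\,\mathrm{DH}(dy).
$$
The simply connected cover of $\Aut^0(W,\Delta)$ acts on $L$, and hence
on $M$, commuting with $\C^*$. Its Weyl group preserves $\mathrm{DH}$
and therefore fixes $\xi$. By semisimplicity, $\xi$ is tangent to the
fiberwise $S^1$. Then \eqref{eq:fut} forces $\langle\xi,\cdot\rangle=bx$,
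and we are in the situation of (1).

Similarly, any K\"ahler-Ricci soliton on $M$ becomes, after an
automorphism, an $e^{\langle\xi,\cdot\rangle}$-soliton for $T$ (see
\cite{TZ}). The same argument with the function
$\int_Pe^{\langle\xi,y\rangle}\mathrm{DH}(dy)$ shows that
$\langle\xi,\cdot\rangle=-\tau x$. This proves (4), and with it
Theorem~\ref{thm:main}.

\section{Examples}\label{sec:ex}

The first two examples illustrate the existence statement, and the last
two prove Theorem~\ref{thm:counter}.

\begin{Example}
Let $V$ be K\"ahler-Einstein with $p\ge2$, and let $\delta\ge1$. Then
$\beta_0\ge0$ and $\beta_0(\ord_D)=1-\frac1{\delta(p+1)}>0$. As $D$ is
smooth and connected, $\beta_{1/\delta}(\nu)=A_V(\nu)-\nu(D)/\delta$ is
nonnegative, and it is positive unless $\nu$ is a multiple of $\ord_D$.
Since $\delta<2$, it follows that $\beta_{1/4}>0$. So $S_W^{L,D}$ admits
a Sasaki-Einstein metric for all $Z$ and $L$ as in
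Assumption~\ref{ass}. For instance, we may take $V=\PP^p$, any smooth
hypersurface $D$ of degree $d$ with $p+1\le d\le2p$, and $L_V=\cO(k)$
with $d-p-1<k\le p$.
\end{Example}

\begin{Example}\label{ex:quadric}
Let $V=Q^p$ be the smooth quadric with $p\ge2$, and let $D$ be a smooth
hyperplane section. Then $\delta=1/p$ and $\cS_V(\ord_D)=p/(p+1)$, so
$$
\beta_c(\ord_D)=\frac{1-pc}{p+1}.
$$
The group $\Aut^0(V,D)$ is the image of the semisimple group
$SO(p+1,\C)$. Its orbits are $D$ and $V\setminus D$, so $D$ is the only
invariant prime divisor over $V$. By \cite[Corollary 4.14]{Zh}, a log
Fano pair with an action of a reductive group is K-polystable if its
$\beta$-invariant is positive on all invariant prime divisors over it.
Using Lemma~\ref{lem:interp} for irrational $c$, we see that $(V,cD)$ is
K-polystable for $0<c<1/p$. For $c>1/p$ it is not K-polystable, since
$\beta_c(\ord_D)<0$.

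If $p\le4$, Lemma~\ref{lem:quarter} therefore shows that $S_W^{L,D}$
always admits a Sasaki-Einstein metric.
\end{Example}

\begin{Example}\label{ex:counter}
In Example~\ref{ex:quadric}, let $p=5$ and $L_V=\cO(4)$. For $l\ge0$,
let $Z=(\PP^1)^l$ and $L_Z=\cO(1,\dots,1)$. Then
$$
N=6+l,\qquad\lambda=\tfrac45,\qquad\delta=\tfrac15,\qquad\mu_k=\tfrac12,
$$
and $\Aut^0(W,\Delta)$ is semisimple. We claim that, for every $l$,
\begin{equation}\label{eq:gap}
\ckr<0.185<\tfrac15<0.201<\cse .
\end{equation}

We apply \eqref{eq:lower} with $t=\frac12$. The factors coming from $Z$
are then equal to $1$, so that for all $l$
$$
f_{1/2}(y)=\begin{cases}(1+3y/10)^5,&-2\le y\le0,\\
(1+y/10)^5,&0\le y\le2/3.\end{cases}
$$
The integrals of $|y|^kf_{1/2}$ over these two intervals are the
rational numbers
$$
2^{k+1}\sum_{i=0}^5\binom5i\frac{(-3/5)^i}{k+i+1}
\quad\text{and}\quad
\Bigl(\frac23\Bigr)^{k+1}\sum_{i=0}^5\binom5i\frac{15^{-i}}{k+i+1}.
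$$
Rounded to six decimal places, they are:
$$
\begin{array}{c|ccc}
&k=0&k=1&k=2\\\hline
{[-2,0]}&0.553280&0.259566&0.209478\\
{[0,2/3]}&0.788161&0.276814&0.126241
\end{array}
$$
Thus $I_0$, $I_1$ and $I_2$ equal $1.341441$, $0.017248$ and $0.335719$,
with errors at most $10^{-6}$. In \eqref{eq:lower} the numerator exceeds
$0.0907$ and the denominator is less than $0.4501$. Hence $\cse>0.201$.

Since $(1+x/2)^l$ is log-concave, Lemma~\ref{lem:cut} shows that it
suffices to bound $\ckr$ for $l=0$. With respect to $e^{-ax}\phi^5dx$,
the mean of $x_+$ decreases in $a$ and the mean of $x_-$ increases in
$a$. Both equal $\ckr$ at $a=\tau$. So $\ckr$ is at most the larger of
the two means at $a=4$. Put
$$
G_k^+:=\int_0^1s^k\Bigl(1+\frac{3s}5\Bigr)^5e^{-4s}ds,\qquad
G_k^-:=\int_0^1s^k\Bigl(1-\frac{4s}5\Bigr)^5e^{4s}ds .
$$
Integration by parts gives the following, where the coefficients in the
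middle terms are exact:
\begin{align*}
G_0^+&=\tfrac14\,(2.4723625-17.8688725\,e^{-4})>0.536,\\
G_0^-&=\tfrac14\,(0.10432\,e^4-3.5104)>0.546,\\
G_1^+&=\tfrac1{12}\,(5-83.88608\,e^{-4}-2G_0^+)<0.2,\\
G_1^-&=\tfrac1{16}\,(5-0.00032\,e^4-4G_0^-)<0.175 .
\end{align*}
Hence $\ckr<0.2/1.082<0.185$, and \eqref{eq:gap} is proved.

By Example~\ref{ex:quadric}, $(V,\ckr D)$ is K-polystable and
$(V,\cse D)$ is not. By Theorem~\ref{thm:main}\,(3) and (4), $M$ has a
K\"ahler-Ricci soliton, while $S_W^{L,D}$ admits no Sasaki-Einstein
metric for any Reeb field. The case $l=0$ is the sixfold described in
Theorem~\ref{thm:counter}. This example also shows that $\frac14$ cannot
be replaced by any positive number less than $\frac15$ in
Theorem~\ref{thm:main}\,(2).
\end{Example}

\begin{Example}
Let $V$ be the quintic del Pezzo fourfold, so that $-K_V=\cO_V(3)$, and
let $D$ be a general member of $|\cO_V(2)|$. Liu and Wang
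\cite[Theorem 1.5]{LW} proved that $(V,cD)$ is K-semistable exactly for
$\frac19\le c\le\frac78$. They also proved that the double cover of $V$
branched along $D$ is K-stable \cite[Theorem 1.1]{LW}. By the
correspondence between double covers and pairs recalled there,
$(V,\frac12D)$ is K-stable and $\Aut^0(V,D)$ is trivial. By
Lemma~\ref{lem:interp}, $(V,cD)$ is K-polystable for
$\frac19<c<\frac12$, while it is not K-polystable for $0<c<\frac19$.

Let $L_V=\cO_V(2)$, and take $Z$ and $L_Z$ as in
Example~\ref{ex:counter}. Then $N=5+l$ and $\lambda=\delta=\frac23$. The
function $f_{1/2}$ equals $(1+y/6)^4$ on $[-2,0]$ and $(1-y/2)^4$ on
$[0,\frac23]$. The integrals of $|y|^kf_{1/2}$ over these intervals are
$6^{k+1}J_k$ and $2^{k+1}J_k$, where $J_k:=\int_0^{1/3}s^k(1-s)^4ds$. To
seven decimal places,
$$
J_0=0.1736626,\qquad J_1=0.0216278,\qquad J_2=0.0040891 .
$$
In \eqref{eq:lower} the numerator exceeds $0.101$ and the denominator is
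less than $0.794$. Hence $\frac19<\cse<\frac14$ for all $l$.

On the other hand, $\log f+lx^2/18$ is concave on $[-1,1]$, because the
second derivative of $\log(1+x/2)$ is at most $-\frac19$ there. We apply
Lemma~\ref{lem:cut} with $w_2=e^{-lx^2/18}$ on $[-1,1]$. Truncating a
centered Gaussian decreases the mean of $|x|$, so
$$
\ckr\le c(w_2)\le\frac3{\sqrt{2\pi l}}<\frac19\qquad\text{for } l\ge117.
$$
For these $l$, Theorem~\ref{thm:main} shows that $S_W^{L,D}$ admits a
Sasaki-Einstein metric, although $M$ has no K\"ahler-Ricci soliton. This
completes the proof of Theorem~\ref{thm:counter}.
\end{Example}

\end{document}
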